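\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\fits}{\preccurlyeq}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\diam}{\hspace*{\fill}$\Diamond$}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Ellipsoids in dimension six and higher]{The embedding capacity of symplectic ellipsoids in dimension six and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

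\begin{abstract}
Volume and the Ekeland--Hofer capacities both obstruct symplectic embeddings of one ellipsoid into another. We prove that in dimension six an embedding exists as soon as the volume allows it and the Ekeland--Hofer capacities allow it with a factor $2$ to spare. No volume is lost, and the factor $2$ is optimal. In dimension $2n$ the same statement holds with the factor $36\,n^{1/3}$. We also obtain a version of Guth's embedding theorem for ellipsoids in which the constants in front of the volume and of the smallest axis are both sharp. The constructions use no holomorphic curves. We place the fiber surface of the trefoil knot in the boundary of an arbitrary $4$-dimensional ellipsoid, and combine it with a rearrangement argument from the recent solution of the higher dimensional ball packing problem.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
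\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Statement of results}

In dimension four it is known when one ellipsoid embeds symplectically in another. McDuff and Schlenk~\cite{MS} computed the answer when the target is a ball, and Hutchings~\cite{Hu} and McDuff~\cite{M2} showed that embedded contact homology decides the general case. The introduction of~\cite{MS} raises two further questions. How much of the problem is seen by the invariants that come from periodic orbits? And what is the right condition in higher dimensions, where the four dimensional tools are missing and the obvious analog of the four dimensional answer is false? For the second question there is not even a conjecture; see~\cite{MSi,Si}. This paper answers both questions in dimension six up to a factor $2$, which is optimal and does not affect the volume.

For a list $a=(a_1,\dots,a_n)$ of positive numbers, called the \emph{axes}, put
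$$
E(a)\,:=\,\Bigl\{z\in\C^n \;\Big|\; \sum_j \frac{\pi|z_j|^2}{a_j}\le 1\Bigr\}.
$$
Its volume is $a_1\cdots a_n/n!$. Our object of study is
$$
c(a,b)\,:=\,\inf\bigl\{\mu \mid E(a)\text{ embeds symplectically in }E(\mu b)\bigr\}.
$$
If $X$ is a finite disjoint union of ellipsoids, we write $X\fits E(b)$ when, for every $\ka<1$, the union obtained by multiplying all axes by $\ka$ embeds symplectically in $\Int E(b)$. This relation is transitive, and $E(a)\fits E(b)$ means that $c(a,b)\le1$. If in addition the volumes agree, $X$ \emph{fully fills} $E(b)$.

The $k$th Ekeland--Hofer capacity $c_k(a)$ of $E(a)$ is the $k$th smallest of the numbers $\ell a_j$, with $\ell\ge1$ and $1\le j\le n$, counted with repetitions. These numbers are the actions of the periodic orbits in the coordinate planes. The capacities are monotone under symplectic embeddings~\cite{EH,CHLS}. Hence, with
$$
v(a,b):=\Bigl(\frac{a_1\cdots a_n}{b_1\cdots b_n}\Bigr)^{1/n},
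\qquad
e(a,b):=\sup_{k\ge1}\frac{c_k(a)}{c_k(b)},
$$
we always have $c\ge\max(v,e)$. Equality fails already in dimension four~\cite{M1}. Our main result is an inequality in the other direction.

\begin{thm}\label{thm:main}
\begin{itemize}
\item[(i)] For any two ellipsoids of dimension six,
$$
\max(v,e)\;\le\; c\;\le\;\max(v,2e).
$$
\item[(ii)] For any two ellipsoids of dimension $2n$ we have $c\le\max\bigl(v,\,36\,n^{1/3}e\bigr)$.
\item[(iii)] For each $n\ge3$ and $\mu<2$ there are two ellipsoids of dimension $2n$ with $c>\max(v,\mu e)$.
\end{itemize}
\end{thm}

Thus in dimension six $c$ is determined exactly, and equals the volume bound, wherever $v\ge 2e$. Everywhere else it is determined by the periodic orbits up to a factor $2$.

Guth~\cite{Gu} proved that a polydisc embeds in another one if its smallest factor and its volume are both smaller than those of the target by a large dimensional constant. For ellipsoids we find the best values of these two constants. The dependence on the dimension moves to a condition on the second axis of the target.

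\begin{thm}\label{thm:thin}
Let $n\ge3$ and $b_1\le\dots\le b_n$. Let $X$ be a finite disjoint union of $2n$-dimensional ellipsoids, each of which has an axis $x$ with
$$
2x\le b_1\qquad\text{and}\qquad 54\,n^{4/3}x\le b_2 .
$$
Then $X\fits E(b)$ if and only if $\vol X\le\vol E(b)$.
\end{thm}

The factor $2$ cannot be lowered, however much the second condition is strengthened, and the factor $54\,n^{4/3}$ cannot be replaced by a number less than $n-1$; see Remark~\ref{rmk:sharp}. Here are two concrete consequences of our methods.

\begin{cor}\label{cor:ex}
\begin{itemize}
\item[(i)] Let $b_1\le b_2$. The ellipsoid $E(1,S,S)$ fully fills $E\bigl(b_1,b_2,\frac{S^2}{b_1b_2}\bigr)$ for all large $S$ if and only if $b_1\ge2$ and $b_2\ge3$. In that case it does so for all $S\ge b_1b_2$.
\item[(ii)] If $1\le s\le t$ and $st\ge 91\frac18$, then $E(1,s,t)$ fully fills a ball.
\end{itemize}
\end{cor}

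\begin{rmk}\label{rmk:earlier}
(i) The closest earlier result on full fillings is due to Buse and Hind~\cite{BH1,BH2}. By iterating four dimensional embeddings, they showed that $c(a,b)=v(a,b)$ once the ratio of the largest to the smallest axis of $E(a)$ exceeds a constant depending on $b$. The constant in~\cite{BH2} is larger than $10^{13}$ for the six dimensional ball, and grows faster than exponentially with $n$.

(ii) Guth's construction gives embeddings $E(1,S,S)\to E(2,10,2S^2)$; see~\cite{Gu} and \cite[\S1.1]{MS}. Hind and Kerman~\cite{HK} found the optimal size of the first two factors when the last factor is unbounded. This led to the stabilized embedding problem, which McDuff and Siegel~\cite{MSi} solved for the ball. Those constructions lose volume. Corollary~\ref{cor:ex}~(i) shows that the loss can be avoided completely.

(iii) For packings of a ball by balls in dimension at least six, the exact answer was conjectured by Siegel and Yao~\cite{SY} and proved in~\cite{OAI}. One of our two main tools comes from that proof, as explained in \S\ref{ss:meth}.

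(iv) We do not compute $c$ in dimension six when $v<2e$. The four dimensional staircase of~\cite{MS} suggests that the exact answer there is intricate. We also do not know whether the constant in Theorem~\ref{thm:main}~(ii) can be made independent of $n$.
\diam
\end{rmk}

\subsection{Method of proof}\label{ss:meth}

All our embeddings are compositions of two basic ones. In the next two statements the axes need not be in increasing order.

\begin{thm}\label{thm:crit}
Let $n\ge2$, and let $X$ be a finite disjoint union of ellipsoids $E(a)$, each of which satisfies
\begin{equation}\label{eq:crit}
2a_1\le b_1,\qquad 3a_1\le b_n,\qquad a_j\le b_j\quad\text{for } 2\le j\le n-1 .
\end{equation}
If $\vol X\le\vol E(b)$, then $X\fits E(b)$.
\end{thm}

Nothing is required of $a_n$. For $n\ge3$ neither of the numbers $2$ and $3$ can be lowered, by Lemma~\ref{le:HK}. For $n=2$ and $b_1=b_2$, the theorem recovers the fact that $E(1,s)$ fully fills a ball when $s\ge9$, which in~\cite{MS} rests on Seiberg--Witten theory.

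The second embedding is essentially known; compare Opshtein~\cite{Op}. We include the short proof.

\begin{prop}\label{prop:hopf}
$E\bigl(\frac{b_1b_n}{b_1+b_n},\,b_2,\dots,b_{n-1},\,b_1+b_n\bigr)$ fully fills $E(b)$.
\end{prop}

We will use Theorem~\ref{thm:crit} in two ways. As the last step of a construction, it spreads a long ellipsoid over the whole target. Before that, it trades two long axes for one, as follows.

\begin{defn}
A {\bf splitting move} on a list of axes replaces three entries $x,y,z$ with $z\ge6x$ by the entries $2x,\ 3x,\ \frac{yz}{6x}$.
\end{defn}

\begin{cor}\label{cor:split}
If $a'$ is obtained from $a$ by splitting moves, then $E(a)$ fully fills $E(a')$.
\end{cor}

\begin{proof}
For a single move, order the two lists as $(x,y,\dots,z)$ and $\bigl(2x,\frac{yz}{6x},\dots,3x\bigr)$. They have the same product and satisfy~\eqref{eq:crit}.
\end{proof}

The proof of Theorem~\ref{thm:crit} has two parts. In the first we show that, up to an arbitrarily small loss, $E(b)$ is a bundle over a punctured torus with fiber $E(x_0,b_2,\dots,b_{n-1})$, where $x_0=\min(b_1/2,\,b_n/3)$. For $E(2,3)$ the punctured torus is a fiber surface of the trefoil knot, which is a surface of section for the Reeb flow with return time $1$. The Reeb flow of an irrational ellipsoid has no knotted periodic orbit. Nevertheless, we can place the same surface in its boundary so that the flow sweeps out almost all of the boundary before the surface returns to itself.

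In the second part we fill this bundle. Condition~\eqref{eq:crit} says that $E(a_1,\dots,a_{n-1})$ fits into the fiber. The last axis has to lie along the base, and in general there is too little area over the center of the fiber and too much near its edge. The handle of the base allows one to move area from one place to the other, so that only the total volume matters.

\begin{rmk}
The mechanism of the second part is due to~\cite{OAI}, which was in turn motivated by Edtmair's use of commutators~\cite{Ed2}. Lemma~\ref{le:comp} and Proposition~\ref{prop:handle} are versions, for ellipsoidal fibers, of the comparison lemma and the surface packing lemma of~\cite{OAI}. Their proofs are short in this case, and we give them in full.

In~\cite{OAI} the bundles come from algebraic degenerations of projective space, in the tradition of Biran~\cite{B}. The new points here are the bundle with optimal fiber in an arbitrary ellipsoid, the use of a \emph{long} axis of the target as a fiber direction (which gives the splitting move), and the reduction to the Ekeland--Hofer capacities. Punctured tori entered the subject through the work of Guth and Polterovich~\cite{Gu}. Surfaces of section are used to build embeddings in~\cite{Ed1}. The description of the fiber of a torus knot as a thickened bipartite graph is classical~\cite{Ly}.
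\diam
\end{rmk}

\subsection{Outline of paper}

Section~\ref{s:found} explains how a surface in the boundary of $E(b_1,b_n)$ gives a bundle inside $E(b)$, and proves Proposition~\ref{prop:hopf}. Section~\ref{s:tref} proves Theorem~\ref{thm:crit}, using a lemma on rearrangements that is established in Appendix~\ref{app}.

The other two sections use only the statements in \S\ref{ss:meth}, together with the obstruction of Hind and Kerman for the claims of sharpness. Section~\ref{s:six} proves parts (i) and (iii) of Theorem~\ref{thm:main} and Corollary~\ref{cor:ex}. Section~\ref{s:high} proves Theorem~\ref{thm:main}~(ii) and Theorem~\ref{thm:thin}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Foundations}\label{s:found}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Basic observations}

Put $m=n-1$. For $u\in\C^m$ we write $p_j=\pi|u_j|^2$ and $\theta_j=\frac1{2\pi}\arg u_j$, so that the standard form is $\om=\sum dp_j\wedge d\theta_j$. Hamiltonian vector fields are defined by $\iota_{X_F}\om=-dF$.

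The letter $V$ always denotes an ellipsoid in $\C^m$, and $\Delta=p(V)$ is its moment simplex. Functions on $\Delta$ are also regarded as functions on $V$. The ellipsoid $E(a)\subset\C^m\times\C$ consists of the pairs $(u,w)$ with $u\in E(a_1,\dots,a_m)$ and $\pi|w|^2\le h_a(u)$, where
$$
h_a(p)\,:=\,a_n\max\Bigl(0,\;1-\sum_{j\le m}\frac{p_j}{a_j}\Bigr).
$$

We say that a finite disjoint union $X$ of ellipsoids $E(a)$ \emph{lies over} $V$ if each $E(a_1,\dots,a_m)$ is contained in $\Int V$. Its \emph{profile} $h$ is then the sum of the functions $h_a$. The profile is convex and nonnegative, it vanishes at the nonzero vertices of $\Delta$, and $\int_\Delta h=\vol X$.

We use the following standard planar map; see~\cite{Tr} and \cite[\S3.1]{Sch}. It sends concentric circles to curves that are close to nested rectangles.

\begin{lemma}\label{le:tray}
For every closed disc $D\subset\C$ centered at $0$ and every $\eta>0$, there is a symplectic embedding
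$$
(y,t)\colon D\to\bigl((0,\infty)\times(0,1),\,dy\wedge dt\bigr)
$$
with $y(w)<\pi|w|^2+\eta$.
\end{lemma}

\begin{lemma}\label{le:layer}
Let $X$ lie over $V$ with profile $h$, and let $k_-,k_+$ be continuous functions on $\Delta$ with $k_+-k_->h$. Then $X$ embeds symplectically in
$$
\bigl\{(y,t,u)\in\R\times(0,1)\times\Int V \mid k_-(u)<y<k_+(u)\bigr\}
$$
with the form $dy\wedge dt+\om$.
\end{lemma}

\begin{proof}
Let $h_1,\dots,h_N$ be the profiles of the components. By uniform approximation there are $\eta>0$ and polynomials $k_1,\dots,k_N$ in $p$ such that $k_-<k_1$ and $k_i+h_i+\eta<k_{i+1}$ on $\Delta$, where $k_{N+1}:=k_+$. Lemma~\ref{le:tray}, applied to the last coordinate, embeds the $i$th component in $\{0<y<h_i+\eta\}$. The symplectomorphism
$$
(y,t,p,\theta)\mapsto\bigl(y+k_i(p),\,t,\,p,\,\theta-t\nabla k_i(p)\bigr)
$$
moves this set to $\{k_i<y<k_i+h_i+\eta\}$. These $N$ layers are disjoint.
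\end{proof}

\subsection{Pages}

Let $Y=\partial E(b_1,b_n)$, lying in the space $\C^2$ with coordinates $z_1,z_n$. On $Y$ we use the angles $\theta_1,\theta_n\in\R/\Z$ of these coordinates and the function $\tau=\pi|z_n|^2/b_n\in[0,1]$. The standard contact form and its Reeb flow are
$$
\alpha=b_1(1-\tau)\,d\theta_1+b_n\tau\,d\theta_n,
\qquad
\Phi_t(\tau,\theta_1,\theta_n)=\Bigl(\tau,\ \theta_1+\frac t{b_1},\ \theta_n+\frac t{b_n}\Bigr).
$$
If a surface $\Si\subset Y$ is transverse to the flow, then $\la:=\alpha|_\Si$ is a primitive of an area form on $\Si$. The Liouville field $Z$ of $\Si$ is defined by $\iota_Zd\la=\la$.

\begin{defn}\label{def:page}
A {\bf page of height $x$} is an embedded surface $\Si\subset Y$ without boundary, transverse to the Reeb flow, such that
\begin{itemize}
\item[(i)] $\Phi_t(\Si)\cap\Si=\emptyset$ for $0<t<x$;
\item[(ii)] the flow $L^s$ of $Z$ is defined on all of $\Si$ for all $s\le0$.
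\end{itemize}
\end{defn}

\begin{prop}\label{prop:model}
Let $\Si$ be a page of height $x$ and let $0<\eps<\frac12$. Put
\begin{equation}\label{eq:model}
\nu=\frac{p_1}{x}+\sum_{j=2}^m\frac{p_j}{b_j},\qquad V=\{\nu\le1-2\eps\},\qquad H=1-\eps-\nu .
\end{equation}
Then $\bigl(\Si\times\Int V,\ \om+d(H\la)\bigr)$ embeds symplectically in $\Int E(b)$.
\end{prop}

\begin{proof}
The form is symplectic because its top power is $n\,H\,d\la\wedge\om^m$ and $H\ge\eps$. Let $(y,t)$ be the map of Lemma~\ref{le:tray} in the variable $u_1$, chosen so that $y<p_1+\eps x$. Define functions on $V$ by
$$
T=x(1-t),\qquad r=1-\frac yx-\sum_{j=2}^m\frac{p_j}{b_j}.
$$
Then $0<T<x$ and $r>H>0$. For $(q,u)\in\Si\times \Int V$ put
$$
(z_1,z_n)=\sqrt r\;\Phi_T\bigl(L^{\log(H/r)}q\bigr),\qquad z_j=e^{2\pi iT/b_j}u_j\quad(2\le j\le m).
$$
This point lies in $\Int E(b)$, since $\sum_j\pi|z_j|^2/b_j=1-y/x<1$.

We have $(L^s)^*\la=e^s\la$ and $\la(Z)=0$. Hence the standard Liouville form of $\C^n$ pulls back to
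$$
r\Bigl(\frac Hr\la+dT\Bigr)+\sum_{j=2}^mp_j\Bigl(d\theta_j+\frac{dT}{b_j}\Bigr)
\;=\;H\la+(y-x)\,dt+\sum_{j=2}^mp_j\,d\theta_j .
$$
The differential of this form is $d(H\la)+\om$.

It remains to check injectivity. By Definition~\ref{def:page}~(i), the pair $(z_1,z_n)$ determines $r$, $T$ and $L^{\log(H/r)}q$. The other coordinates then determine $u_2,\dots,u_m$. From these data we recover $y$ and $t$, hence $u_1$, and finally $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hopf}]
Let $\Si$ be the annulus $\{\theta_1+\theta_n=0,\ 0<\tau<1\}$. On it $\la=\sigma\,d\theta_n$, where $\sigma=b_n\tau-b_1(1-\tau)$ ranges over $(-b_1,b_n)$, and $Z=\sigma\partial_\sigma$. Along the Reeb flow, $\theta_1+\theta_n$ grows at the rate $1/x$, where $x=b_1b_n/(b_1+b_n)$. So $\Si$ is a page of height $x$.

With $y=\sigma H$ and $t=\theta_n$, the bundle of Proposition~\ref{prop:model} becomes the region $\{-b_1H<y<b_nH\}$ with the form $dy\wedge dt+\om$. Given $\ka<1$, choose $\eps$ with $\ka<1-2\eps$. After its axes are multiplied by $\ka$, the ellipsoid in the statement lies over $V$ and has profile $(b_1+b_n)\max(0,\ka-\nu)<(b_1+b_n)H$. Now apply Lemma~\ref{le:layer}.
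\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The trefoil page}\label{s:tref}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Main results}

Put
$$
x_0=\min\Bigl(\frac{b_1}2,\frac{b_n}3\Bigr),\qquad A_0=\frac{b_1b_n}{x_0}=\max(2b_n,3b_1).
$$

\begin{prop}\label{prop:tref}
For all $0<x<x_0$ and $A_1<A_0$ there is a page of height $x$ in $Y$ that is diffeomorphic to a once punctured torus and has finite area greater than $A_1$.
\end{prop}

\begin{prop}\label{prop:handle}
Let $\Si$ be a once punctured torus with an area form $d\la$ of finite total area $A$, and let $H$ be a positive affine function on $\Delta$. If $X$ lies over $V$ and $\vol X<A\int_\Delta H$, then $X$ embeds symplectically in $\bigl(\Si\times\Int V,\ \om+d(H\la)\bigr)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Fix $\ka<1$, and let $X_\ka$ be obtained from $X$ by multiplying all axes by $\ka$. Define $V$ and $H$ by~\eqref{eq:model}. If $x<x_0$ is close to $x_0$ and $\eps$ is small, then $X_\ka$ lies over $V$ by~\eqref{eq:crit}. As $x\to x_0$ and $\eps\to0$,
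$$
A_0\int_\Delta H\;\longrightarrow\;\frac{A_0\,x_0\,b_2\cdots b_{n-1}}{n!}\;=\;\vol E(b)\;>\;\vol X_\ka .
$$
So we can fix $x$ and $\eps$, and then take a page from Proposition~\ref{prop:tref} whose area $A$ satisfies $A\int_\Delta H>\vol X_\ka$. Propositions~\ref{prop:handle} and~\ref{prop:model} embed $X_\ka$ in $\Int E(b)$.
\end{proof}

\subsection{Constructing the page}

We now prove Proposition~\ref{prop:tref}. Choose $0<\tau_0<\tau_1<1$, both close to $1$ or both close to $0$, so that
\begin{equation}\label{eq:area}
2b_n\tau_0+3b_1(1-\tau_1)>A_1 .
\end{equation}
Let $g\colon[0,1]\to[0,1]$ be smooth and nondecreasing, with $g=0$ on $[0,\tau_0]$ and $g=1$ on $[\tau_1,1]$. Choose $s_0>0$ with
\begin{equation}\label{eq:s0}
2s_0<\min\Bigl(\frac12-\frac x{b_1},\ \frac13-\frac x{b_n}\Bigr).
\end{equation}
For $i\in\{0,1\}$ and $j\in\{0,1,2\}$ consider the open discs
$$
D_i=\{\theta_1=\tfrac i2,\ \tau<\tau_0\},\qquad D_j'=\{\theta_n=\tfrac j3,\ \tau>\tau_1\},
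$$
and the bands $B_{ij}$ given by
$$
\theta_1=\tfrac i2-s\,g(\tau),\qquad \theta_n=\tfrac j3+s\bigl(1-g(\tau)\bigr),\qquad 0<\tau<1,\quad |s|<s_0 .
$$
The six bands are disjoint. The band $B_{ij}$ lies in $D_i$ for $\tau<\tau_0$ and in $D_j'$ for $\tau>\tau_1$. So the union $\Si$ of the discs and bands is an embedded surface.

\medskip\noindent
{\bf Step 1:} {\it Area and Liouville flow.}
On $D_i$ we have $\la=b_n\tau\,d\theta_n$, and on $D_j'$ we have $\la=b_1(1-\tau)\,d\theta_1$. Thus these are standard discs of areas $b_n\tau_0$ and $b_1(1-\tau_1)$, with radial Liouville fields. On a band,
\begin{align*}
\la&=\bigl(b_n\tau(1-g)-b_1(1-\tau)g\bigr)\,ds-s\,g'\,\bigl(b_1(1-\tau)+b_n\tau\bigr)\,d\tau,\\
d\la&=\bigl(b_1g+b_n(1-g)\bigr)\,d\tau\wedge ds .
\end{align*}
Hence $d\la$ is an area form, which means that $\Si$ is transverse to the Reeb flow. The area is finite, and it exceeds $A_1$ by~\eqref{eq:area}. Moreover
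$$
ds(Z)=s\,g'\,\frac{b_1(1-\tau)+b_n\tau}{b_1g+b_n(1-g)} .
$$
So $|s|$ does not increase along a backward trajectory in a band. A backward trajectory that enters a disc moves towards its center. This proves Definition~\ref{def:page}~(ii).

\medskip\noindent
{\bf Step 2:} {\it Height.}
Suppose that $q$ and $\Phi_t(q)$ both lie in $\Si$, with $0<t<x$. They have the same value of $\tau$. If $\tau<\tau_0$, then $t/b_1\in\frac12\Z$. If $\tau>\tau_1$, then $t/b_n\in\frac13\Z$. Both are impossible because $t<x_0$. Otherwise both points lie on bands, so that
$$
\frac t{b_1}=\frac i2-\delta\,g(\tau),\qquad \frac t{b_n}=\frac j3+\delta\bigl(1-g(\tau)\bigr)
$$
for some integers $i,j$ and some $\delta$ with $|\delta|<2s_0$. By~\eqref{eq:s0} we have $i=j=0$. Then the first equation gives $\delta<0$ and the second gives $\delta>0$, a contradiction.

\medskip\noindent
{\bf Step 3:} {\it Topology.}
The surface $\Si$ is oriented by $d\la$, and consists of the discs $D_0,D_1$ joined by the three strips $B_{0j}\cup D_j'\cup B_{1j}$. Such a surface is a pair of pants if the cyclic orders of the strips around the two discs are opposite, and is a once punctured torus if they agree. Both discs are oriented by $d\tau\wedge d\theta_n$, and on both the $j$th strip is attached at $\theta_n=j/3$. So the cyclic orders agree.
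\qed

\subsection{Using the handle}

The proof of Proposition~\ref{prop:handle} needs the following lemma from~\cite{OAI}, which turns an inequality between integrals into a pointwise one. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{le:comp}
Let $P$ be a continuous concave function on $\Delta$ that has positive integral and is positive at the nonzero vertices. Then there are a continuous function $K$ on $\Delta$ and a Hamiltonian isotopy $(\psi_\xi)_{0\le\xi\le1}$ from the identity to a map $\psi$, generated by a Hamiltonian with compact support in $\Int V$, such that
$$
(K-P)\circ\psi<K\quad\text{on }V.
$$
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:handle}]
We deform the symplectic form to one in which $X$ can be seen, and then return by Moser's argument.

\medskip\noindent
{\bf Step 1:} {\it Data on the fiber.}
Let $h$ be the profile of $X$. Choose $A'<A$ such that $P=A'H-h$ has positive integral. Lemma~\ref{le:comp} applies to $P$. If $k$ is a polynomial in $p$ that is close enough to $K-A'H$, then
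\begin{equation}\label{eq:gap}
(k+h)\circ\psi<k+A'H .
\end{equation}
Put $k_\xi=0$ for $0\le\xi\le1$. For $1\le\xi\le2$ put $k_\xi=(\xi-1)k$ and $\psi_\xi=\psi$. Then $k_\xi\circ\psi_\xi<k_\xi+A'H$ for all $\xi\in[0,2]$. Indeed, this is clear for $\xi\le1$, it holds at $\xi=2$ by~\eqref{eq:gap}, and both sides are affine in $\xi$ on $[1,2]$. By compactness there is $\delta>0$ such that $A'+2\delta<A$ and
\begin{align}
(k_\xi+2\delta H)\circ\psi_\xi&<k_\xi+A'H\qquad\text{for all }\xi\in[0,2],\label{eq:gap1}\\
(k+\delta H+h+\delta)\circ\psi&<k+A'H .\label{eq:gap2}
\end{align}

\medskip\noindent
{\bf Step 2:} {\it Data on the base.}
Choose a nonseparating annulus $N=[0,2]\times\R/\Z$ in $\Si$, with positively oriented coordinates $(s,t)$. There is a closed $1$-form $\beta$ on $\Si$ with compact support that equals $dt$ on $N$. To find it, take the Poincar\'e dual of a closed curve that crosses $N$ once, and correct it by an exact form. This is where the handle is used.

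Let $\chi\colon[0,2]\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $[0,1]$ and to $1$ near $2$. Put $\sigma(s)=A'\chi(s)+\delta s$. Since $A'+2\delta<A$, there is an area form on $\Si$ of total area $A$ that equals $\sigma'(s)\,ds\wedge dt$ on $N$ and equals $d\la$ outside a compact set. It has a primitive $\la_1$ that equals $\la$ outside a compact set. After adding a multiple of $\beta$ and the differential of a compactly supported function, we have $\la_1=\sigma(s)\,dt$ on $N$.

\medskip\noindent
{\bf Step 3:} {\it A path of symplectic forms.}
For $\xi\in[0,2]$ we define a $1$-form $\Ga_\xi$ on $\Si\times V$ in three pieces, and put $\Omega_\xi=\om+d\Ga_\xi$.

Over $\Si\smallsetminus N$ put
\begin{equation}\label{eq:out}
\Ga_\xi=H\la_1+k_\xi\,\beta .
\end{equation}
Since $H$ and $k_\xi$ depend only on $p$, we have $dH\wedge dk_\xi\wedge\om^{m-1}=0$. Hence $\Omega_\xi^n=n\,H\,d\la_1\wedge\om^m\ne0$.

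Over $\{0\le s\le1\}$ we twist the fiber. Let $\rho\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Put $\phi_s=\psi_{\rho(s)\min(\xi,1)}$, and let $F_s$ be the compactly supported Hamiltonian that generates this isotopy. Put
$$
\Ga_\xi=\bigl((k_\xi+\delta sH)\circ\phi_s\bigr)\,dt+(F_s\circ\phi_s)\,ds .
$$
Then $\Omega_\xi$ is the pullback of the symplectic form $\om+d\bigl((k_\xi+\delta sH)\,dt\bigr)$ under $(s,t,u)\mapsto(s,t,\phi_s(u))$.

Over $\{1\le s\le2\}$ put $\Ga_\xi=G_\xi\,dt$, where
$$
G_\xi=(1-\chi)\,(k_\xi+\delta sH)\circ\psi_\xi+\chi\,\bigl(k_\xi+(A'+\delta s)H\bigr).
$$
Here $\Omega_\xi$ is symplectic because
\begin{multline*}
\partial_sG_\xi=\chi'\,\bigl(k_\xi+(A'+\delta s)H-(k_\xi+\delta sH)\circ\psi_\xi\bigr)\\
+\delta\bigl((1-\chi)\,H\circ\psi_\xi+\chi H\bigr)
\end{multline*}
is positive by~\eqref{eq:gap1}.

The last two definitions agree near $s=1$, and they agree with~\eqref{eq:out} near $s=0$ and $s=2$. Also $\Ga_0=H\la_1$. For $-1\le\xi\le0$ we interpolate linearly from $\Ga_{-1}=H\la$ to $\Ga_0$. These forms $\Omega_\xi$ are symplectic too, since $d\la$ and $d\la_1$ are both positive.

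\medskip\noindent
{\bf Step 4:} {\it Moser's argument.}
The path $\Ga_\xi$, $-1\le\xi\le2$, is piecewise smooth. Define the vector field $W_\xi$ by $\iota_{W_\xi}\Omega_\xi=-\partial_\xi\Ga_\xi$. It vanishes over the complement of a compact subset of $\Si$. We claim that it is tangent to $\Si\times\partial V$.

Let $\nu$ be the linear function of $p$ that equals $1$ on $\partial V$, and regard $X_\nu$ as a vertical vector field on $\Si\times V$. The forms $\Ga_\xi$ vanish on vertical vectors. Near $\Si\times\partial V$ they are invariant under the torus action on $V$, so that $\iota_{X_\nu}\Omega_\xi=-d\nu$ there. Therefore
$$
d\nu(W_\xi)=\Omega_\xi(W_\xi,X_\nu)=-(\partial_\xi\Ga_\xi)(X_\nu)=0
$$
near $\Si\times\partial V$, as claimed. So the flow of $W_\xi$ exists for all $\xi$, and it identifies $(\Si\times\Int V,\Omega_{-1})$ with $(\Si\times\Int V,\Omega_2)$.

\medskip\noindent
{\bf Step 5:} {\it Embedding $X$.}
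On $\{1<s<2,\ 0<t<1\}\times\Int V$ the map
$$
(s,t,u)\mapsto\bigl(G_2(s,u),\,t,\,\psi(u)\bigr)
$$
is injective and pulls $dy\wedge dt+\om$ back to $\Omega_2$. Its image is the region
$$
k+\delta H\;<\;y\;<\;\bigl(k+(A'+2\delta)H\bigr)\circ\psi^{-1}.
$$
By~\eqref{eq:gap2}, this contains the region between $k_-=k+\delta H$ and $k_+=k_-+h+\delta$. Lemma~\ref{le:layer} embeds $X$ there.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Dimension six}\label{s:six}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The upper bound}

After rescaling $b$ so that $\max(v,2e)=1$, Theorem~\ref{thm:main}~(i) follows from the next statement. Only five capacities are needed.

\begin{prop}\label{prop:six}
Let $n=3$. If $\vol E(a)\le\vol E(b)$ and $2c_k(a)\le c_k(b)$ for $k\le5$, then $E(a)\fits E(b)$.
\end{prop}

\begin{proof}
Write $a=(x,y,z)$ with $x\le y\le z$, and let $b_1\le b_2\le b_3$. The first capacity gives $2x\le b_1$. Whenever we apply Theorem~\ref{thm:crit}, we list the axes in the order in which~\eqref{eq:crit} holds.

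\medskip\noindent
{\bf Case 1:} $2y\le b_2$.
By Proposition~\ref{prop:hopf} it suffices to embed in
$$
E\Bigl(b_1,\ \frac{b_2b_3}{b_2+b_3},\ b_2+b_3\Bigr).
$$
The middle axis is at least $b_2/2\ge y$, and the last is at least $4x$. So Theorem~\ref{thm:crit} applies.

\medskip
In the remaining cases $2y>b_2\ge c_2(b)\ge2c_2(a)=2\min(2x,y)$. Hence $4x\le b_2$.

\medskip\noindent
{\bf Case 2:} $2y>b_2$ and $y\le b_3$.
Apply Theorem~\ref{thm:crit} to the lists $(x,y,z)$ and $(b_1,b_3,b_2)$.

\medskip\noindent
{\bf Case 3:} $y>b_3$.
Now $2c_3(a)\le c_3(b)\le b_3<y$. So $c_3(a)=3x$, and
\begin{equation}\label{eq:6x}
6x\le c_3(b)\le b_3<y\le z .
\end{equation}
By Corollary~\ref{cor:split} we may replace $E(a)$ by $E(2x,3x,z')$, where $z'=yz/6x$.

If $3x\le b_1$, apply Theorem~\ref{thm:crit} to $(2x,3x,z')$ and $(b_2,b_1,b_3)$. This is possible because $4x\le b_2$ and $6x\le b_3$.

Suppose that $b_1<3x$. Since $c_3(b)\le\max(2b_1,b_2)$, inequality~\eqref{eq:6x} forces $6x\le b_2$. It also shows that $c_5(a)=5x$. Looking at the five numbers $b_1,2b_1,3b_1,b_2,b_3$, we find
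$$
10x\le c_5(b)\le\max(3b_1,b_3),
$$
and hence $10x\le b_3$. So Theorem~\ref{thm:crit} applies to $(3x,2x,z')$ and $(b_2,b_1,b_3)$.
\end{proof}

\subsection{Sharpness and examples}

Write $B^{2k}(s)=E(s,\dots,s)\subset\C^k$. Hind and Kerman \cite[Theorems 1.1 and 1.5]{HK} proved the following. We have converted their radii to areas.

\begin{thm}\label{thm:HK}
Let $n\ge3$. Let $U=B^4(s)$ with $s<3$, or $U=B^2(s)\times B^2(s')$ with $s<2$. If $S$ is sufficiently large, then $B^2(1)\times B^{2n-2}(S)$ does not embed symplectically in $U\times\C^{n-2}$.
\end{thm}

\begin{lemma}\label{le:HK}
Let $n\ge3$ and $b_1\le b_2$, and suppose that $b_1<2$ or $b_2<3$. If $S$ is sufficiently large, then $E(1,S,\dots,S)\fits E(b_1,\dots,b_n)$ fails for every choice of $b_3,\dots,b_n$.
\end{lemma}

\begin{proof}
Choose $\ka<1$ such that $b_1<2\ka^2$ or $b_2<3\ka^2$. The ellipsoid $E(\ka,\ka S,\dots,\ka S)$ contains $B^2(\ka^2)\times B^{2n-2}\bigl(\ka(1-\ka)S\bigr)$. The ellipsoid $E(b)$ lies both in $B^2(b_1)\times B^2(b_2)\times\C^{n-2}$ and in $B^4(b_2)\times\C^{n-2}$. Divide all areas by $\ka^2$ and apply Theorem~\ref{thm:HK}.
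\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (iii)]
Choose $b_1\in(\mu,2)$, and then $b_2\ge b_1$ so large that $1/b_1+(n-1)/b_2\le1/\mu$. Let $a=(1,S,\dots,S)$ with $S$ as in Lemma~\ref{le:HK}. Take $b_3,\dots,b_n\ge b_2$ so large that $v(a,b)\le1$. We have $c_k(a)\le k$, while
$$
k\;\le\;\sum_j\Bigl\lfloor\frac{c_k(b)}{b_j}\Bigr\rfloor\;\le\;\frac{c_k(b)}\mu .
$$
Thus $\mu\,e(a,b)\le1$. But $c(a,b)>1$ by Lemma~\ref{le:HK}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
(i) Necessity is Lemma~\ref{le:HK}. For sufficiency apply Theorem~\ref{thm:crit} to $(1,S,S)$ and $\bigl(b_1,\frac{S^2}{b_1b_2},b_2\bigr)$.

(ii) Put $\mu=(st)^{1/3}\ge\frac92$. If $\mu\ge6$, then $2c_k(1,s,t)\le2k\le c_k(\mu,\mu,\mu)$, and Proposition~\ref{prop:six} applies. If $\mu\le6$, then $s\le\mu^{3/2}\le3\mu$. Theorem~\ref{thm:crit} and two applications of Proposition~\ref{prop:hopf} give
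$$
E(1,s,t)\fits E\bigl(\tfrac\mu2,3\mu,\tfrac{2\mu}3\bigr)\fits E\bigl(\tfrac\mu2,\mu,2\mu\bigr)\fits E(\mu,\mu,\mu).
$$
All four ellipsoids have the same volume.
\end{proof}

\begin{rmk}\label{rmk:sharp}
Lemma~\ref{le:HK} shows that the condition $2x\le b_1$ in Theorem~\ref{thm:thin} is optimal. As for the second condition, let $S\ge n$ and $L\ge\mu$. The capacity $c_{n-1}$ equals $n-1$ on $E(1,S,\dots,S)$ and equals $\mu$ on $E(\mu,\dots,\mu,L)$. So an embedding requires $\mu\ge n-1$, however large the volume of the target is.
\diam
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Higher dimensions}\label{s:high}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Reduction by splitting moves}

To apply Theorem~\ref{thm:crit} we must first make all axes but one short. For a list $a$ and $d>0$ put
$$
w_a(d)\,:=\,\sum_{a_i\le d}a_i^{-3/4}.
$$
The exponent is chosen so that $2^{-3/4}+3^{-3/4}>1$. Thus replacing an entry $x\le d/3$ by $2x$ and $3x$ increases $w_a(d)$.

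\begin{lemma}\label{le:reduce}
Let $a_1\le\dots\le a_n$ and $d_1\le\dots\le d_{n-1}$, where $n\ge2$. Suppose that for each $j\le n-1$
\begin{equation}\label{eq:inv}
a_j\le d_j\qquad\text{or}\qquad w_a(d_j)\ge\sum_{i\le j}(d_i/6)^{-3/4}.
\end{equation}
Then finitely many splitting moves and a reordering turn $a$ into a list $a'$ with $a_j'\le d_j$ for all $j\le n-1$.
\end{lemma}

\begin{proof}
We use induction on $n$. Either alternative for $j=1$ gives $a_1\le d_1$, which settles the case $n=2$. We may assume that $a_l>d_l$ for some $l\le n-1$, since otherwise there is nothing to do. Then $n\ge3$ and $a_n\ge a_{n-1}>d_1$.

\medskip\noindent
{\bf Case 1:} $6a_1>d_1$.
Set aside $a_1$ and $d_1$. For $j\ge2$, the left side of the second alternative in~\eqref{eq:inv} drops by $a_1^{-3/4}$, and the right side drops by the larger amount $(d_1/6)^{-3/4}$. The first alternative is unaffected. So the inductive hypothesis applies to the shorter lists.

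\medskip\noindent
{\bf Case 2:} $6a_1\le d_1$.
Then $a_n>6a_1$, and we perform the splitting move on $a_1,a_{n-1},a_n$. The new entries $2a_1$ and $3a_1$ are at most $d_1$. We claim that the new list, in increasing order, again satisfies~\eqref{eq:inv}.

Suppose that $a_j\le d_j$. The move removes at most two of $a_1,\dots,a_j$, and it adds two entries that are at most $d_j$. So the first alternative persists. Suppose instead that $a_j>d_j$. Then $a_{n-1}$ and $a_n$ did not contribute to $w_a(d_j)$. So this sum increases, and the second alternative persists.

The move increases the number of entries that are at most $d_1$. Therefore, after finitely many repetitions, we are finished or we are in Case~1.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main} (ii)]
The case $n=1$ is trivial, so let $n\ge2$ and put $C=36\,n^{1/3}$. After rescaling $b$ we may assume that $\vol E(a)\le\vol E(b)$ and that $C\,c_k(a)\le c_k(b)$ for all $k$. We must show that $E(a)\fits E(b)$. Put both lists in increasing order.

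Fix $j\le n-1$, and let $k=\sum_{i\le j}\lfloor b_j/b_i\rfloor$. Then $c_k(b)\le b_j$, and so $c_k(a)\le b_j/C$. Therefore
$$
\sum_{a_i\le b_j/C}\frac{b_j}{Ca_i}\;\ge\;k\;\ge\;\frac12\sum_{i\le j}\frac{b_j}{b_i}.
$$
Using the subadditivity of $t\mapsto t^{3/4}$, then this estimate, and then H\"older's inequality, we obtain
$$
w_a(b_j/3)\;\ge\;\Bigl(\sum_{a_i\le b_j/C}\frac1{a_i}\Bigr)^{3/4}
\ge\; n^{1/4}\Bigl(\sum_{i\le j}\frac{18}{b_i}\Bigr)^{3/4}
\ge\;\sum_{i\le j}(b_i/18)^{-3/4}.
$$
So Lemma~\ref{le:reduce} applies with $d_j=b_j/3$. By Corollary~\ref{cor:split}, $E(a)$ fully fills an ellipsoid $E(a')$ with $a_j'\le b_j/3$ for $j\le n-1$. Theorem~\ref{thm:crit} gives $E(a')\fits E(b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
The volume condition is clearly necessary. For the converse, we claim that each component $E(a)$ of $X$ fully fills an ellipsoid $E(a')$ with
\begin{equation}\label{eq:goal}
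a_1'\le b_1\qquad\text{and}\qquad a_j'\le b_j/3\quad\text{for }2\le j\le n-1 .
\end{equation}
Given this, the theorem follows by exchanging the first two axes in all the lists and applying Theorem~\ref{thm:crit} to the union of the $E(a')$.

Put $a$ in increasing order. We may take $x=a_1$. If $a_{n-1}\le b_2/3$, then $a$ itself satisfies~\eqref{eq:goal}. Otherwise $a_n>6x$, and we perform the splitting move on $x,a_{n-1},a_n$. Set aside the new entry $a_1':=2x\le b_1$. The remaining list has $n-1$ entries, one of which is $3x\le b_2/3$. By hypothesis,
$$
(3x)^{-3/4}\;\ge\;n\,(b_2/18)^{-3/4}\;\ge\;\sum_{i=2}^{n-1}(b_i/18)^{-3/4}.
$$
So Lemma~\ref{le:reduce} applies to this list, with the bounds $b_2/3,\dots,b_{n-1}/3$. Together with Corollary~\ref{cor:split}, this proves the claim.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Rearrangements of convex functions}\label{app}
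%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Here we prove Lemma~\ref{le:comp}. The argument is that of~\cite{OAI}, with some simplifications that are possible because $\Delta$ is a simplex.

\subsection{Realizing a rearrangement}

For a continuous convex function $g$ on $[0,L]$, let $g^*(s)$ be the minimum of $\max_Ig$ over the closed intervals $I\subset[0,L]$ of length $s$. The sublevel sets of $g$ are intervals, so $g^*$ is the increasing rearrangement of $g$. Any modulus of continuity for $g$ is also one for $g^*$, and the minimizing intervals can be chosen to increase with $s$.

Fix $j$ and write $p'=(p_i)_{i\ne j}$. The slice of $\Delta$ at $p'$ is an interval $[0,L(p')]$, where $L$ is an affine function on a simplex $\Delta'$. For a continuous convex function $G$ on $\Delta$, define $R_jG$ by rearranging $G$ on each slice.

The function $R_jG$ is continuous. It is also convex: a convex combination of minimizing intervals in two slices is an interval of the right length in the intermediate slice, and convexity bounds $G$ on it. The operator $R_j$ preserves integrals, maxima and minima. It preserves order and commutes with adding constants, so it does not increase uniform distances.

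Put $R=R_m\cdots R_1$. At $p_j=0$ the function $R_jG$ equals the minimum of $G$ on the slice. Applying this for each $j$ in turn gives
\begin{equation}\label{eq:min}
RG(0)=\min G=\min RG .
\end{equation}

\begin{lemma}\label{le:real}
For every continuous convex $G$ and every $\eps>0$, there is a Hamiltonian with compact support in $\Int V$ whose time one map $\psi$ satisfies $G\circ\psi\le RG+\eps$.
\end{lemma}

\begin{proof}
By composing $m$ maps and shrinking $\eps$, it suffices to achieve $G\circ\psi\le R_jG+2\eps$ for a single $j$. For $p'\in\Delta'$ let $g_{p'}$ be the restriction of $G$ to the slice, rescaled to be a function on $[0,1]$. Choose $N\ge2$ so that each $g_{p'}$ varies by less than $\eps$ on intervals of length $2/N$.

\medskip\noindent
{\bf Step 1:} {\it Nested intervals.}
For $1\le i<N$ put $\ell_i=(2i+1)/2N$. We look for numbers $o_i(p')$ such that the closed intervals $J_i$ of length $\ell_i$ and center $\frac12+o_i$ satisfy
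\begin{equation}\label{eq:nest}
J_i\subset\Int J_{i+1},\qquad g_{p'}<g_{p'}^*(\ell_i)+\eps\ \text{ on }J_i,
\end{equation}
where $J_N:=[0,1]$. For a single $p'$, take nested minimizing intervals and multiply all their offsets $o_i$ by $1-1/N$. This gives~\eqref{eq:nest}. These conditions are open in $p'$ and convex in $(o_i)$. So a partition of unity gives solutions $o_i(p')$ that are smooth on $\Delta'$.

\medskip\noindent
{\bf Step 2:} {\it The planar isotopy.}
Let $D$ be the open disc of area $1$. The coordinates $s=\pi|w|^2$ and $\theta$ identify the complement of a radius with $(0,1)^2$. Let $Q_i$ be the rectangle centered at $(\frac12,\frac12)$ with $s$-width $\ell_i$ and $\theta$-width $2i/(2i+1)$. Its area is $i/N$. For all $t\in[0,1]$ and $p'\in\Delta'$, the translates $Q_i+(t\,o_i(p'),0)$ are strictly nested in $(0,1)^2$.

By compactness we can replace each $Q_i$ by a nearby smooth disc $C_i$ of the same area, keeping these translates strictly nested and keeping the bound in~\eqref{eq:nest} on $C_i+(o_i(p'),0)$.

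By Moser's argument, two strictly nested finite families of smooth discs in $D$ with the same areas differ by a compactly supported Hamiltonian isotopy. Use one fixed such isotopy to carry the round discs $\{s\le i/N\}$ to the $C_i$. Follow it by an isotopy that translates each $\partial C_i$ by $(t\,o_i(p'),0)$. This is generated by the sum of the functions $-o_i(p')\,\theta$, each cut off in a thin collar of the corresponding moving circle.

Altogether we get Hamiltonians $F_t(p',\cdot)$ on $D$, smooth in $p'$ and supported in a fixed compact set. Let $\phi_{p'}$ be the time one map, and let $w\in D$ have $\pi|w|^2=s$. If $s\le1-1/N$, let $i\ge1$ be minimal with $s\le i/N$. Then
$$
g_{p'}\bigl(\pi|\phi_{p'}(w)|^2\bigr)<g_{p'}^*(\ell_i)+\eps\le g_{p'}^*(s)+2\eps .
$$
If $s>1-1/N$, the same final bound holds because $g_{p'}\le g_{p'}^*(1)$.

\medskip\noindent
{\bf Step 3:} {\it Lifting to $V$.}
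Let $\chi\colon\Delta'\to[0,1]$ be smooth and vanish near $\{L=0\}$. Choose it equal to $1$ except on slices so short that $G$ varies by less than $\eps$ on them. The Hamiltonian
$$
\chi(p')\,L(p')\;F_{\chi(p')t}\Bigl(p',\,u_j\big/\sqrt{L(p')}\Bigr)
$$
has compact support in $\Int V$. Its flow preserves $p'$, and it moves $u_j$ by the rescaled planar isotopy up to time $\chi(p')$. Where $\chi=1$, Step~2 gives $G\circ\psi\le R_jG+2\eps$. On the other slices this holds for any map that preserves $p'$.
\end{proof}

\subsection{A fixed point}

\begin{proof}[Proof of Lemma~\ref{le:comp}]
Choose $d>0$ so small that $P_1=P-d$ still satisfies the hypotheses, and let $\overline P_1>0$ be its mean. For $0<\gamma<1$ the map $K\mapsto R(\gamma K-P_1)$ is a contraction of the complete metric space of continuous convex functions on $\Delta$. Let $K$ be its fixed point.

Since $R$ preserves integrals, the mean of $K$ is $-\overline P_1/(1-\gamma)$. By~\eqref{eq:min}, $K(0)$ is at most this mean. So we can fix $\gamma$ close to $1$ such that $\gamma K(0)-P_1(0)<0$.

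We claim that $M:=\max K$ is negative. The number $M$ is also the maximum of the convex function $\gamma K-P_1$, which is attained at a vertex of $\Delta$. Suppose that $M\ge0$. Then this vertex is not $0$, by the choice of $\gamma$. At any other vertex $\gamma K-P_1<\gamma M\le M$. This contradiction proves the claim.

Hence $K\le\gamma K$, and therefore
$$
R(K-P)=R(K-P_1)-d\le R(\gamma K-P_1)-d=K-d .
$$
Now apply Lemma~\ref{le:real} to $G=K-P$ with $\eps<d$.
\end{proof}

\begin{thebibliography}{CHLS}

\bibitem[B]{B}
P.~Biran, Lagrangian barriers and symplectic embeddings,
{\it Geom.\ Funct.\ Anal.}~{\bf 11} (2001), 407--464.

\bibitem[BH1]{BH1}
O.~Buse and R.~Hind, Symplectic embeddings of ellipsoids in dimension greater than four,
{\it Geom.\ Topol.}~{\bf 15} (2011), 2091--2110.

\bibitem[BH2]{BH2}
O.~Buse and R.~Hind, Ellipsoid embeddings and symplectic packing stability,
{\it Compos.\ Math.}~{\bf 149} (2013), 889--902; arXiv:1112.1149.

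\bibitem[CHLS]{CHLS}
K.~Cieliebak, H.~Hofer, J.~Latschev and F.~Schlenk, Quantitative symplectic geometry,
{\it Math.\ Sci.\ Res.\ Inst.\ Publ.}~{\bf 54}, Cambridge Univ.\ Press, 2007, 1--44.

\bibitem[Ed1]{Ed1}
O.~Edtmair, Disk-like surfaces of section and symplectic capacities,
{\it Geom.\ Funct.\ Anal.}~{\bf 34} (2024).

\bibitem[Ed2]{Ed2}
O.~Edtmair, Packing stability and the subleading asymptotics of symplectic Weyl laws,
arXiv:2509.15390.

\bibitem[EH]{EH}
I.~Ekeland and H.~Hofer, Symplectic topology and Hamiltonian dynamics II,
{\it Math.\ Z.}~{\bf 203} (1990), 553--567.

\bibitem[Gu]{Gu}
L.~Guth, Symplectic embeddings of polydisks,
{\it Invent.\ Math.}~{\bf 172} (2008), 477--489.

\bibitem[HK]{HK}
R.~Hind and E.~Kerman, New obstructions to symplectic embeddings,
{\it Invent.\ Math.}~{\bf 196} (2014), 383--452; correction, {\it ibid.}~{\bf 214} (2018). Theorem numbers refer to arXiv:0906.4296.

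\bibitem[Hu]{Hu}
M.~Hutchings, Quantitative embedded contact homology,
{\it J.~Differential Geom.}~{\bf 88} (2011), 231--266.

\bibitem[Ly]{Ly}
H.~C.~Lyon, Torus knots in the complements of links and surfaces,
{\it Michigan Math.\ J.}~{\bf 27} (1980), 39--46.

\bibitem[M1]{M1}
D.~McDuff, Symplectic embeddings of $4$-dimensional ellipsoids,
{\it J.~Topol.}~{\bf 2} (2009), 1--22.

\bibitem[M2]{M2}
D.~McDuff, The Hofer conjecture on embedding symplectic ellipsoids,
{\it J.~Differential Geom.}~{\bf 88} (2011), 519--532.

\bibitem[MS]{MS}
D.~McDuff and F.~Schlenk, The embedding capacity of $4$-dimensional symplectic ellipsoids,
{\it Ann.\ of Math.}~{\bf 175} (2012), 1191--1282.

\bibitem[MSi]{MSi}
D.~McDuff and K.~Siegel, Sesquicuspidal curves, scattering diagrams, and symplectic nonsqueezing,
arXiv:2412.00561.

\bibitem[OAI]{OAI}
OpenAI, Symplectic ball packings in higher dimensions,
preprint, September 2026, github.com/openai/math.

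\bibitem[Op]{Op}
E.~Opshtein, Singular polarizations and ellipsoid packings,
{\it Int.\ Math.\ Res.\ Not.} (2013), 2568--2600.

\bibitem[Sch]{Sch}
F.~Schlenk, {\it Embedding Problems in Symplectic Geometry},
de Gruyter, Berlin, 2005.

\bibitem[Si]{Si}
K.~Siegel, Lectures on stabilized ellipsoid embeddings,
arXiv:2511.12925.

\bibitem[SY]{SY}
K.~Siegel and Y.~Yao, On symplectic packing problems in higher dimensions,
arXiv:2312.13224.

\bibitem[Tr]{Tr}
L.~Traynor, Symplectic packing constructions,
{\it J.~Differential Geom.}~{\bf 42} (1995), 411--429.

\end{thebibliography}
\end{document}
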